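\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\title{Harmonic spheres in Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\step}[1]{\medskip\noindent\textit{#1.}}

\begin{document}

\begin{abstract}
We prove the Sacks--Uhlenbeck existence theorem for Alexandrov spaces with curvature bounded below: every closed Alexandrov space that is not aspherical contains a nonconstant conformal harmonic $2$-sphere.
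Its area is bounded from above and below in terms of dimension, diameter, and volume.
We also show that every min-max width is the total energy of finitely many such spheres.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

Sacks and Uhlenbeck \cite{SU} proved that a closed Riemannian manifold whose universal cover is not contractible contains a branched minimal $2$-sphere.
If $\pi_2\neq0$, the sphere is found by minimization, and this half of the theorem has been extended to a large class of metric spaces \cite{MVW}.
If $\pi_2=0$, as for any metric on $S^n$ with $n\ge3$, it has to be found as a saddle point.
To our knowledge this half has remained open for Alexandrov spaces.
We prove it here, using the method of uniformly concave functions on which Fujioka, Mitsuishi, and Yamaguchi \cite{FMY} based their Lipschitz homotopy stability theorem.

We first say what a harmonic sphere is (details are in Section \ref{sec:pre}).
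Let $M$ be a \textit{closed} Alexandrov space, i.e., a compact one without boundary.
A Lipschitz function $f$ and a continuous function $\lambda$ on $M$ form a \textit{concave pair} if
\[(f\circ c)''\le\lambda\circ c\]
as distributions for every unit-speed shortest path $c$.
We abbreviate this to $f''\le\lambda$.
Let $(S^2,g_0)$ be the round sphere.
A map $u\in W^{1,2}(S^2,M)$ has a pull-back metric $g_u$, an energy density $e(u)=\tr g_u$, and an energy $E(u)=\int e(u)\,dA$.
We call $u$ a \textit{harmonic sphere} if it is conformal, i.e., $g_u=\frac12e(u)g_0$ almost everywhere, and
\begin{equation}\label{eq:harm}
\Delta(f\circ u)\le(\lambda\circ u)\,e(u)
\end{equation}
as distributions for every concave pair $(f,\lambda)$.
Its area is then $E(u)/2$.

The inequality \eqref{eq:harm} is the Euler--Lagrange inequality of $E$ for deformations along gradient flows (Lemma \ref{lem:flow}), so local minimizers satisfy it.
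For unit-speed curves it is the definition of a quasigeodesic \cite{PP:qg}, \cite{Pet}.
Over any smooth part of $M$ it is the usual harmonic map equation (Remark \ref{rem:smooth}).

For $n\ge2$, we write $\mathcal A(n,D,v)$ for the set of closed $n$-dimensional Alexandrov spaces with curvature $\ge-1$, diameter $\le D$, and volume $\ge v>0$.

\begin{thm}\label{thm:main}
There is $C=C(n,D,v)$ with the following property.
If $M\in\mathcal A(n,D,v)$ and the universal cover of $M$ is not contractible, then there is a nonconstant harmonic sphere $u:S^2\to M$.
It is H\"older continuous with exponent $C^{-1}$, and
\[C^{-1}\le\operatorname{Area}(u)\le C.\]
\end{thm}

\begin{cor}\label{cor:main}
Every closed Alexandrov space of dimension $\ge2$ with finite fundamental group contains a nonconstant harmonic sphere.
This applies in particular to closed spaces of curvature $\ge1$ and to the boundary of any convex body in $\mathbb R^{n+1}$, $n\ge 2$.
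\end{cor}

The last case is a two-dimensional counterpart of Pogorelov's closed quasigeodesics on convex surfaces \cite{Pog}.
As with quasigeodesics, we do not claim that our spheres are locally minimizing.

The earlier existence results for harmonic maps into Alexandrov spaces that we know of all concern minimizers.
Mese and Zulkowski \cite{MZ} treated the Dirichlet and Plateau problems for discs under an additional hypothesis on the space.
Lytchak and Wenger \cite{LW}, \cite{LW:reg} treated them in a much larger class of spaces.
Meier, Vikman, and Wenger \cite{MVW} obtained energy minimizing spheres when $\pi_2\neq0$.
Under an \emph{upper} curvature bound, Breiner, Fraser, Huang, Mese, Sargent, and Zhang \cite{B+} proved a Sacks--Uhlenbeck alternative by harmonic replacement.
That method, like the smooth min-max construction of Colding and Minicozzi \cite{CM}, rests on the uniqueness of small harmonic discs.
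Such uniqueness is not available here: near the tip of a sharp cone, even shortest paths fail to be unique at every scale.

\subsection{Widths}

Theorem \ref{thm:main} comes from a more precise statement.
Let $K$ be a compact polyhedron and $F:K\times S^2\to M$ a continuous map.
We call $F$ \textit{trivial} if it is homotopic to a map that is constant on each $\{k\}\times S^2$.
In Section \ref{sec:minmax} we define a \textit{width} $W(F)<\infty$ by a min-max over families of spheres homotopic to $F$.

\begin{thm}\label{thm:width}
Let $M$ be a closed Alexandrov space of dimension $\ge2$.
For every $F$ as above, there are finitely many harmonic spheres $u_1,\dots,u_N$ in $M$ with
\[W(F)=E(u_1)+\dots+E(u_N).\]
If $F$ is not trivial, then $W(F)>0$.
\end{thm}

\subsection{Strategy}

The geometric input is the construction behind \cite[3.1]{FMY}, which goes back to Perelman \cite{Per} and Perelman--Petrunin \cite{PP:ext}.
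A lower volume bound provides so many directions that most of them are transversal to any given geodesic.
Hence every small ball carries a strictly concave function, with constants independent of its center and radius.
The gradient flows of such functions contract balls in \cite{FMY}, and we use them to lower the energy of spheres.
Two difficulties arise.

First, the energy is only lower semicontinuous along a family of maps into $M$.
We therefore deform a map $u$ together with a majorant $g\ge g_u$, and minimize the energy of $g$.
This is in the spirit of the epigraph method of \cite{DM}.
Gradient flows act on majorants by an explicit formula.
Strictly concave functions at infinitesimal scales then force $g=g_u$ at a critical point (Proposition \ref{prop:slack}).
The same proposition later rules out loss of energy by oscillation.

Second, we need a compactness theorem for almost critical maps.
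Neither the usual elliptic system nor the monotonicity formula in the target used by Gr\"uter \cite{Gr} is available.
We replace them by the elementary inequality
\[\int|dw_1\wedge dw_2|\le C_0\|\Delta w_1\|_{L^1}\|\Delta w_2\|_{L^1},\]
applied to distance functions from a net (Section \ref{sec:dens}).

The Lipschitz homotopy stability theorem of \cite{FMY} gives the uniform upper bound for the area.

\step{Organization}
After the preliminaries of Section \ref{sec:pre}, we construct the concave functions in Section \ref{sec:conc}.
Section \ref{sec:minmax} produces an almost harmonic sequence at the level of the width.
Sections \ref{sec:dens} and \ref{sec:cpt} analyze such sequences.
The theorems above are proved in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:pre}

We refer to \cite{AKP}, \cite{BGP}, \cite{Pet} for Alexandrov geometry.
From now on $M\in\mathcal A(n,D,v)$, where $D\ge1$; any closed Alexandrov space of dimension $\ge2$ belongs to such a class after rescaling.

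\subsection{Notation}

The letters $C$ and $c$ stand for positive constants that depend only on $n$, $D$, $v$ and may change from line to line.
We write $|pq|$ for the distance, and $B(p,r)$, $\bar B(p,r)$ for open and closed balls.
The tangent cone at $p$ is $T_p$, and $\uparrow_p^q\in T_p$ is the direction of some shortest path to $q$.
A vector in a nonnegatively curved cone is \textit{linear} if it has an opposite vector.
By the splitting theorem, the linear vectors form a Euclidean factor of the cone.

We use two standard facts.
By the Bishop--Gromov inequality, $cr^n\le\vol B(p,r)\le Cr^n$ for $r\le D$.
If $Z\subset M$ is closed and $0<\ell\le1$, then $\dist_Z''\le C/\ell$ on $\{\dist_Z\ge\ell\}$.

\subsection{Lipschitz homotopy}

We need the following results of Fujioka, Mitsuishi, and Yamaguchi.

\begin{thm}[{\cite[3.1, 6.4, 1.1]{FMY}}]\label{thm:FMY}
Let $M,M'\in\mathcal A(n,D,v)$.
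\begin{enumerate}
\item $M$ is locally contractible, and hence a compact ANR.
\item There are a finite polyhedron $P$ and Lipschitz maps $M\to P\to M$ whose composition is homotopic to the identity.
\item If the Gromov--Hausdorff distance between $M$ and $M'$ is less than $C^{-1}$, then there is a $C$-Lipschitz homotopy equivalence $M'\to M$.
\end{enumerate}
\end{thm}

By (2) and simplicial approximation, every continuous map $K\times S^2\to M$ is homotopic to a Lipschitz map.

\subsection{Sobolev maps}\label{sec:sob}

Let $\Omega\subset S^2$ be open.
A measurable map $u:\Omega\to M$ belongs to $W^{1,2}$ if the compositions $f\circ u$ with all $1$-Lipschitz functions $f$ belong to $W^{1,2}$ and their gradients have a common majorant in $L^2$.
We use the Rellich theorem, the Poincar\'e inequality, and restrictions to almost every circle for such maps; see \cite{KS}, \cite[\S3]{LW}.

For almost every $x$, there are a seminorm $|\cdot|_x$ and a set of density one at $x$ on which, in a chart,
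\[|u(z)u(z')|=|z-z'|_x+o(|z-x|+|z'-x|).\]
Moreover, $|w|_x=\sup_j|d_x(f_j\circ u)(w)|$, where the $f_j$ are the distance functions from a dense sequence of points (\cite{AK}, \cite[\S4]{LW}).

Put $p=u(x)$.
Along some sequence $r\to0$, the maps $z\mapsto u(x+rz)$ into the rescaled spaces $r^{-1}M$ converge locally in measure to a map
\[A:\mathbb R^2\to T_p,\qquad |A(z)A(z')|=|z-z'|_x,\]
sending $0$ to the vertex.
Its values are linear vectors, since $A(-z)$ is opposite to $A(z)$.
Thus $A$ is a linear map into the Euclidean factor of $T_p$, and $g_u(x):=|A\cdot|^2$ is a quadratic form.
We call $A$ a \textit{blow-up} of $u$ at $x$.
The energy $E(u)=\int\tr g_u\,dA$ is that of Korevaar and Schoen \cite{KS}, up to normalization.

By the first variation formula, if $q\neq p$ and $\dist_q\circ u$ is approximately differentiable at $x$, then
\begin{equation}\label{eq:first}
d_x(\dist_q\circ u)=-\langle\uparrow_p^q,A\,\cdot\rangle
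\end{equation}
for any choice of $\uparrow_p^q$.
The formula for $|w|_x$ gives lower semicontinuity: if $u_i\to u$ in $L^2$, $g_{u_i}\le g_i$, and $g_i\,dA$ converges weakly to a tensor-valued measure $G$, then $g_u\,dA\le G$.

\subsection{Gradient flows}

Let $(f,\lambda)$ be a concave pair and $L=\Lip f$.
The gradient flow $\Phi_t=\Phi(\cdot,t)$ of $f$ exists for all $t\ge0$, has speed $\le L$, and is Lipschitz on $M\times[0,T]$ for each $T$.
In a region where $f$ is $\lambda_0$-concave, $\Phi_t$ stretches distances by at most $e^{\lambda_0t}$ (\cite[2.1.4]{Pet}).

We call the pair \textit{strict} if there is $r_f>0$ such that $f$ is $\lambda(p)$-concave on $B(p,r_f)$ for every $p$.
Any concave pair becomes strict when a positive constant is added to $\lambda$.

The next lemma is the infinitesimal form of \cite[2.1.4]{Pet}.
Lytchak and Stadler \cite{LS} used the same kind of variation for harmonic maps into spaces with an upper curvature bound.

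\begin{lem}\label{lem:flow}
Let $(f,\lambda)$ be strict and $u\in W^{1,2}(S^2,M)$.
Let $\theta\ge0$ be a continuous $W^{1,2}$ function with $L\theta<r_f/4$.
Then $\tilde u:=\Phi(u,\theta)$ belongs to $W^{1,2}$, and almost everywhere
\begin{equation}\label{eq:flow}
g_{\tilde u}\le e^{2\theta\lambda(u)}\bigl(g_u+2\,d\theta\cdot d(f\circ u)+L^2d\theta^2\bigr),
\end{equation}
where the dot denotes the symmetric product.
\end{lem}

\begin{proof}
The first assertion holds because $\Phi$ is Lipschitz.
Fix $p$, put $\lambda_0=\lambda(p)$, and take $y,y'\in B(p,r_f/8)$ and $0\le\tau'\le\tau$ with $L\tau<r_f/4$.
All shortest paths below stay in $B(p,r_f)$.
Let $\ell(t)=|\Phi_t(y)y'|$.
The first variation formula, the inequality $df\le\langle\nabla f,\cdot\rangle$, and concavity give, for almost every $t$,
\begin{align*}
\ell\ell'\le-\ell\,df(\uparrow_{\Phi_t(y)}^{y'})&\le f(\Phi_t(y))-f(y')+\lambda_0\ell^2/2\\
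&\le f(y)-f(y')+L^2t+|\lambda_0|\ell^2/2.
\end{align*}
We integrate up to $\delta=\tau-\tau'$ and then apply $\Phi_{\tau'}$ to both points.
This bounds $|\Phi_\tau(y)\Phi_{\tau'}(y')|^2$ by
\[e^{2\lambda_0\tau'}\bigl(|yy'|^2+2\delta(f(y)-f(y'))+L^2\delta^2+|\lambda_0|\delta(|yy'|+L\delta)^2\bigr).\]
Now let $x$ be a point of approximate differentiability of $u$, $\tilde u$, $\theta$, and $f\circ u$, and let $p=u(x)$.
Apply the bound to $(u(x),\theta(x))$ and $(u(z),\theta(z))$, ordered by the value of $\theta$.
Divide by $|z-x|^2$ and let $z\to x$ approximately.
The last term is cubic and disappears, which leaves \eqref{eq:flow}.
\end{proof}

\section{Concave functions}\label{sec:conc}

This section has two goals.
The first is the following form of the concave functions of \cite[3.1]{FMY}.

\begin{prop}\label{prop:conc}
There is $s_0=s_0(n,D,v)>0$ such that for any $p\in M$ and $0<s\le s_0$, there is a concave pair $(f,\lambda)$ with
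\[\Lip f\le Cs,\qquad\lambda\le-1\text{ on }\bar B(p,s),\qquad\lambda=0\text{ outside }B(p,7s).\]
\end{prop}

To state the second, we define a \textit{test system} to be a finite family $\mathcal T=\{(f_j,\lambda_j,\eta_j)\}$, where $(f_j,\lambda_j)$ are concave pairs and $\eta_j\ge0$ are continuous $W^{1,2}$ functions on $S^2$ with disjoint supports.
With $L_j=\Lip f_j$, its \textit{size} is
\[\|\mathcal T\|:=\max_j\|\eta_j\|_\infty(L_j+\|\lambda_j\|_\infty)+\Bigl(\sum_jL_j^2\|d\eta_j\|_2^2\Bigr)^{1/2}.\]
For a Sobolev map $u$ and an integrable function $\rho$, put
\[I(\mathcal T;u,\rho):=\sum_j\int\bigl(\langle d\eta_j,d(f_j\circ u)\rangle+\eta_j\lambda_j(u)\rho\bigr)\,dA.\]
The next proposition says that \eqref{eq:harm} cannot hold with $e(u)$ replaced by a larger density.

\begin{prop}\label{prop:slack}
Let $\Omega\subset S^2$ be open, $u\in W^{1,2}(\Omega,M)$, $e(u)\le\rho\in L^1(\Omega)$, and $\epsilon\ge0$.
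Suppose $I(\mathcal T;u,\rho)\ge-\epsilon\|\mathcal T\|$ whenever the $\eta_j$ are smooth and supported in $\Omega$.
Then
\[\int_\Omega(\rho-e(u))\,dA\le C\epsilon\Bigl(1+\int_\Omega\rho\,dA\Bigr).\]
\end{prop}

\subsection{Counting directions}

Everything rests on Perelman's counting argument (\cite[3.6]{Per}, \cite[3.5]{FMY}).

\begin{lem}\label{lem:count}
There is $C_n$, depending only on $n$, with the following property.
Let $1\le d\le n$ and $0<a<1$.
Let $\xi_1,\dots,\xi_N$ be unit vectors with mutual angles $\ge a$ in a nonnegatively curved cone $T$ of dimension $\le d$.
If $N>C_na^{2-d}$, then every linear vector $w\in T$ satisfies
\[\max_j|\langle\xi_j,w\rangle|\ge a|w|/10.\]
\end{lem}

\begin{proof}
Suppose not, and split $T=\mathbb Rw\times T'$.
Then each $\xi_j$ is within angle $a/4$ of a unit vector of $T'$.
We get $N$ unit vectors of $T'$ with mutual angles $\ge a/2$.
Since $\dim T'\le d-1$, volume comparison gives $N\le C_na^{2-d}$.
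\end{proof}

\begin{lem}\label{lem:net}
There are $b=b(n,D,v)\in(0,1)$ and a set $Q\subset M$ with $\#Q\le C$ such that for any $y\in M$ and any linear $w\in T_y$,
\[\sum_{q\in Q,\ |qy|\ge b}\langle\uparrow_y^q,w\rangle^2\ge c|w|^2.\]
\end{lem}

\begin{proof}
Let $Q$ be a maximal $b$-separated set.
It has at least $cb^{-n}$ points, and at most $C$ of them lie in $B(y,b)$; here $c$ and $C$ do not depend on $b$.
Cover $[b,D]$ by intervals of length $b/4$.
For small $b$, one of them contains $|qy|$ for at least $cb^{1-n}$ points $q\in Q$.
By triangle comparison, the directions to these points have mutual angles $\ge a:=b/(2\sinh D)$.
Fix $b$ so small that $cb^{1-n}>C_na^{2-n}$, and apply Lemma \ref{lem:count}.
\end{proof}

Near a given point, the constant can be made almost sharp along a Euclidean factor.
This is a simple substitute for Nepechiy's almost canonical concave functions \cite{N}.

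\begin{lem}\label{lem:frame}
Let $T_p=\mathbb R^l\times T'$ and $\delta>0$.
There are a neighborhood $V$ of $p$, finitely many points $q_j\notin\bar V$, each joined to $p$ by a unique shortest path, and weights $c_j\ge0$ with $\sum c_j\le C$, such that
\begin{enumerate}
\item $\sum c_j\langle\uparrow_y^{q_j},w\rangle^2\ge(1-\delta)|w|^2$ for all $y\in V$ and all linear $w\in T_y$;
\item $\sum c_j\langle\uparrow_p^{q_j},w\rangle^2\le(1+\delta)|w|^2$ for all $w\in\mathbb R^l$.
\end{enumerate}
The constant $C$ does not depend on $\delta$.
\end{lem}

\begin{proof}
Let $d=n-l$.
The unit ball of $T_p$, and hence that of $T'$, has volume $\ge c$.
So if $d\ge1$, there are $a=a(n,D,v)>0$ and unit vectors $\xi_1,\dots,\xi_N\in T'$ with mutual angles $\ge a$ and $C_na^{2-d}<N\le C$.
If $d=0$ we take none.
Let $\zeta_1,\dots,\zeta_l$ be an orthonormal basis of $\mathbb R^l$.
Give weight $1$ to each $\zeta_\alpha$, weight $0$ to each $-\zeta_\alpha$, and weight $100/a^2$ to each $\xi_\beta$.

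For each $i$, choose shortest paths from $p$ whose directions are within $1/i$ of these vectors.
Choose an interior point $q_j^i$ on each of them, close to $p$, and then a small neighborhood $V_i$ of $p$.
We can do this so that for $y\in V_i$ the comparison angles $\tilde\angle q_j^iyq_{j'}^i$ are within $4/i$ of the angles between the corresponding vectors.
Then (2) holds for all large $i$.

Suppose (1) fails for infinitely many $i$, at points $y_i\in V_i$ and unit linear vectors $w_i$.
Along a subsequence, $T_{y_i}$ converges to a nonnegatively curved cone $T$ of dimension $\le n$, and $w_i$ converges to a unit linear vector $w$.
The directions from $y_i$ to the $q_j^i$ converge to unit vectors whose mutual angles are at least those in $T_p$.
Therefore the limits corresponding to $\pm\zeta_\alpha$ are opposite pairs forming an orthonormal frame.
They split $T=\mathbb R^l\times T''$ with $\dim T''\le d$.
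The limits corresponding to the $\xi_\beta$ lie in $T''$ and have mutual angles $\ge a$.

Write $w=(w',w'')$.
In the limit of the sum in (1), the first group of vectors contributes $|w'|^2$.
The second contributes at least $|w''|^2$ by Lemma \ref{lem:count}.
So the limit is at least $1$, a contradiction.
\end{proof}

\subsection{Construction of the functions}

Fix a smooth nondecreasing function $\varphi$ on $\mathbb R$ such that $\varphi''=-1$ on $[-1,1]$ and $\varphi'=0$ outside $[-3,3]$.
Suppose we are given $p\in M$, points $q_j$ with $|q_jp|\ge\ell$, where $0<\ell\le1$, and weights $c_j\ge0$ with $\sum c_j\le C$.
For $0<s\le\ell/6$, set
\begin{equation}\label{eq:fs}
f_s:=s^2\sum_jc_j\,\varphi\Bigl(\frac{\dist_{q_j}-|q_jp|}{s}\Bigr).
\end{equation}
The $j$-th term is constant on $B(q_j,\ell/2)$.
Along a shortest path, its second derivative is at most $c_j(\varphi''\cdot(\dist_{q_j}')^2+Cs/\ell)$.
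Hence
\begin{equation}\label{eq:fs1}
|f_s|\le Cs^2,\qquad\Lip f_s\le Cs,\qquad f_s''\le C\quad\text{on }M.
\end{equation}
The tangent vector of a shortest path at an interior point is linear.
So if $\sum c_j\langle\uparrow_y^{q_j},w\rangle^2\ge\kappa|w|^2$ for all $y\in B(p,s)$ and all linear $w\in T_y$, then
\begin{equation}\label{eq:fs2}
f_s''\le-\kappa+Cs/\ell\quad\text{on }B(p,s).
\end{equation}

We also need cutoff functions.
Let $\psi$ be smooth and nondecreasing, with $\psi=0$ on $(-\infty,1]$ and $\psi=1$ on $[2,\infty)$.
For $s\le c$, the set $Z=M\setminus B(p,3s)$ is nonempty, and we put $\chi_{p,s}:=\psi(\dist_Z/s)$.
This function equals $1$ on $B(p,s)$, vanishes outside $B(p,3s)$, and satisfies
\begin{equation}\label{eq:chi}
\Lip\chi_{p,s}\le C/s,\qquad\chi_{p,s}''\le C/s^2.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:conc}]
Form $f_{2s}$ from the points $q\in Q$ with $|qp|\ge b/2$.
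By Lemma \ref{lem:net}, we can choose the weights so that \eqref{eq:fs2} applies with $\kappa=2$.
Then $f_{2s}''\le-1$ on $B(p,2s)$ if $s_0$ is small.
Add a constant so that $0\le f_{2s}\le Cs^2$, and let $f=\chi_{p,2s}f_{2s}$.
By \eqref{eq:fs1}, \eqref{eq:chi}, and the product rule, $\Lip f\le Cs$ and $f''\le C$.
Since $f=f_{2s}$ on $B(p,2s)$ and $f=0$ outside $B(p,6s)$, a function $\lambda$ as required exists.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:slack}]
Fix $\delta\in(0,1/4)$ and a smooth function $0\le\eta\le1$, $\eta\not\equiv0$, supported in the open unit disc.

\step{Step 1}
Let $x$ be a Lebesgue point of $\rho$ and $e(u)$ at which $u$ has a blow-up $A$.
We use a stereographic chart centered at $x$ and isometric at $x$, and write $D_r$ for the disc of radius $r$ in it.
Let $p=u(x)$, and apply Lemma \ref{lem:frame} with $\mathbb R^l$ the image of $A$.
Put $R=2\sqrt{1+\rho(x)}$, so that $|Az|<R/2$ for $|z|\le1$.

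For small $r$, let $s=Rr$, $f=f_s$, and $\eta_r(z)=\eta(z/r)$.
By \eqref{eq:fs1} and \eqref{eq:fs2}, there is a concave pair $(f,\lambda)$ with $|\lambda|\le C$ and $\lambda=-1+2\delta$ on $B(p,s/2)$.
Let $r\to0$ along the sequence that defines $A$.
The proportion of $D_r$ on which $u\notin B(p,s/2)$ tends to zero.
Since $x$ is a Lebesgue point of $\rho$,
\[\int\eta_r\lambda(u)\rho\,dA=-r^2(1-2\delta)\rho(x)\int\eta+o(r^2).\]

By the first variation formula, the functions $z\mapsto r^{-2}f(u(rz))$ converge boundedly and in measure on the unit disc to
\[H(z)=R^2\sum_jc_j\,\varphi\bigl(-\langle\uparrow_p^{q_j},Az\rangle/R\bigr).\]
Lemma \ref{lem:frame}(2) gives $-\Delta H\le(1+\delta)e(u)(x)$ on the unit disc.
Moving the derivatives onto $\eta_r$, passing to the limit, and moving them back, we get
\[\int\langle d\eta_r,d(f\circ u)\rangle\,dA\le r^2(1+\delta)e(u)(x)\int\eta+o(r^2).\]
Thus there are arbitrarily small $r$ for which the triple $(f,\lambda,\eta_r)$ satisfies
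\begin{gather*}
I(\{(f,\lambda,\eta_r)\};u,\rho)\le-c\int_{D_r}(\rho-e(u))\,dA+C\delta\int_{D_r}(1+\rho)\,dA,\\
\Lip f+\|\lambda\|_\infty\le C,\qquad(\Lip f)^2\|d\eta_r\|_2^2\le C\int_{D_r}(1+\rho)\,dA.
\end{gather*}

\step{Step 2}
By the Vitali covering theorem, almost all of $\Omega$ is covered by disjoint discs of this kind.
Any finite number of them define a test system of size at most $C(1+\int_\Omega\rho\,dA)$.
Apply the hypothesis to these systems, exhaust $\Omega$, and let $\delta\to0$.
\end{proof}

\section{Min-max}\label{sec:minmax}

In this section we define the width and realize it by an almost harmonic sequence.
For a symmetric $2$-tensor $g$ and a Riemannian metric $\gamma$ on $S^2$, let $g^\circ$ be the trace-free part of $g$, and put
\[E(g,\gamma):=\int\tr_\gamma g\,dA_\gamma.\]

\begin{dfn}\label{dfn:sweep}
A \textit{sweepout} is a family $\sigma=(u_k,g_k,\gamma_k)_{k\in K}$ such that
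\begin{enumerate}
\item $u_k\in W^{1,2}(S^2,M)$, and $(k,x)\mapsto u_k(x)$ is continuous;
\item $g_k$ is an integrable symmetric $2$-tensor with $g_{u_k}\le g_k$ almost everywhere, and $k\mapsto g_k\,dA$ is weakly continuous as a family of tensor-valued measures;
\item $\gamma_k$ is a Riemannian metric on $S^2$, continuous in $(k,x)$.
\end{enumerate}
The function $k\mapsto E(g_k,\gamma_k)$ is continuous, and we denote its maximum by $\mathcal E(\sigma)$.
The \textit{width} $W(F)$ is the infimum of $\mathcal E(\sigma)$ over all sweepouts for which $(k,x)\mapsto u_k(x)$ is homotopic to $F$.
\end{dfn}

We let the conformal structure vary, as in \cite{J}, \cite{CM}.
If $F$ is homotopic to an $L$-Lipschitz map, then taking $g_k=L^2g_0$ and $\gamma_k=g_0$ shows
\begin{equation}\label{eq:upper}
W(F)\le8\pi L^2.
\end{equation}
In particular, the width is finite.

\begin{dfn}\label{dfn:ah}
A sequence $u_i\in W^{1,2}(S^2,M)$ of bounded energy is \textit{almost harmonic} if $\int|g_{u_i}^\circ|\,dA\to0$ and, for every concave pair $(f,\lambda)$, there are $\epsilon_i\to0$ such that
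\begin{equation}\label{eq:ah}
\int\bigl(\langle d\eta,d(f\circ u_i)\rangle+\eta\lambda(u_i)e(u_i)\bigr)\,dA\ge-\epsilon_i(\|\eta\|_\infty+\|d\eta\|_2)
\end{equation}
for all $0\le\eta\in W^{1,2}\cap L^\infty$.
\end{dfn}

By mollification it suffices to check smooth $\eta$.
The notion is preserved when each $u_i$ is composed with a M\"obius transformation.

\begin{thm}\label{thm:minmax}
There is an almost harmonic sequence with $E(u_i)\to W(F)$.
If $W(F)=0$, then $F$ is trivial.
\end{thm}

For a sweepout $\sigma$, let $\phi_k:(S^2,g_0)\to(S^2,\gamma_k)$ be the conformal homeomorphism that fixes three given points.
It is quasiconformal with respect to $g_0$.
By \cite{AB}, it is continuous in $(k,x)$, and scaling the Beltrami coefficients to zero deforms the family to the identity.
Composition with $\phi_k$ preserves $W^{1,2}$ and transforms all the conformally invariant integrals for $\gamma_k$ into those for $g_0$.

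\begin{proof}[Proof of Theorem \ref{thm:minmax}]
Write $W=W(F)$.

\step{Step 1}
Suppose $W=0$.
For any $\epsilon>0$, composing with $\phi_k$ gives a continuous family $(u_k)$ homotopic to $F$ with $E(u_k)<\epsilon$ for all $k$.
Embed $M$ isometrically in a Banach space.
Let $u_{k,r}(x)$ be the average of $u_k$ over the spherical ball $B(x,r)$, for $0<r\le\pi$, and let $u_{k,0}=u_k$.
This is continuous in $(k,r,x)$, and $u_{k,\pi}$ is constant.
By the Poincar\'e inequality, all these averages lie within $C\sqrt\epsilon$ of $M$.
Since $M$ is a compact ANR, for small $\epsilon$ we can retract them to $M$.
Thus $F$ is trivial.

\step{Step 2}
Now let $W$ be arbitrary.
Given $0<\epsilon<1/4$, choose a sweepout $\sigma^0$ in the class of $F$ with $\mathcal E(\sigma^0)\le W+\epsilon^2$.
Measuring tensors and areas with $\gamma_k^0$, define
\[\mathbf d(\sigma,\sigma'):=\sup_k\Bigl(\sup_x|u_k(x)u_k'(x)|+\int|g_k-g_k'|+\sup_x|\gamma_k-\gamma_k'|\Bigr).\]
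The sweepouts in the class of $F$ with $\mathbf d(\cdot,\sigma^0)\le1/2$ form a complete metric space.
Indeed, the inequality $g_{u_k}\le g_k$ passes to limits by lower semicontinuity, and uniformly close maps into $M$ are homotopic.
The function $\mathcal E$ is continuous on this space.
Ekeland's variational principle \cite{E} gives $\sigma$ with $\mathbf d(\sigma,\sigma^0)\le\epsilon$ and $W\le\mathcal E(\sigma)\le W+\epsilon^2$ such that
\begin{equation}\label{eq:ek}
\mathcal E(\sigma')\ge\mathcal E(\sigma)-\epsilon\,\mathbf d(\sigma,\sigma')
\end{equation}
for all $\sigma'$ in the space.

\step{Step 3}
We use two kinds of \textit{moves} on a triple $(u,g,\gamma)$, each depending on a small time $t\ge0$.
Sizes and integrals are taken with respect to $\gamma$.
\begin{enumerate}
\item[(a)] A continuous symmetric $2$-tensor $\beta$ replaces $\gamma$ by $\gamma+t\beta$.
Its \textit{size} is $\sup|\beta|$, and its \textit{slope} is $-\int\langle g^\circ,\beta\rangle$.
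\item[(b)] A test system $\mathcal T$ of strict pairs replaces $u$ and $g$, on the support of each $\eta_j$, by
\[\Phi^j(u,t\eta_j),\qquad e^{2t\eta_j\lambda_j(u)}\bigl(g+2t\,d\eta_j\cdot d(f_j\circ u)+t^2L_j^2d\eta_j^2\bigr),\]
where $\Phi^j$ is the gradient flow of $f_j$.
Its \textit{size} is $\|\mathcal T\|$, and its \textit{slope} is $2I(\mathcal T;u,\tr g)$.
\end{enumerate}
By Lemma \ref{lem:flow}, both moves preserve the inequality $g_u\le g$.
Both change $E(g,\gamma)$ by $t\cdot\text{slope}+O(t^2)$.
By the Cauchy--Schwarz inequality, a move of size $\le1$ displaces the triple by at most $C_1t+O(t^2)$ in the three norms defining $\mathbf d$.
Here and in the next step, $C_1$ depends only on $W$.

If $u_k\to u$ uniformly with bounded energy, then $d(f_j\circ u_k)\to d(f_j\circ u)$ weakly in $L^2$.
This has two consequences.
The slope of a fixed move is continuous along a sweepout, as is its size.
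Also, performing a fixed move with a time depending continuously on $k$ produces a new sweepout in the same homotopy class.

\step{Step 4}
Let $K_0$ be the compact set of $k$ with $E(g_k,\gamma_k)=\mathcal E(\sigma)$.
We claim that at some $k\in K_0$, every move of size $<1$ has slope $\ge-2C_1\epsilon$.

Otherwise, we can cover $K_0$ by finitely many open sets $U_\alpha$, each with a move that has size $<1$ and slope $<-2C_1\epsilon$ throughout $U_\alpha$.
Choose continuous functions $\psi_\alpha\ge0$ supported in $U_\alpha$, with $\sum\psi_\alpha\le1$ everywhere and $\sum\psi_\alpha=1$ near $K_0$.
Perform these moves one after another with times $t\psi_\alpha(k)$, and call the result $\sigma^t$.

Every intermediate sweepout is within $O(t)$ of $\sigma$.
By the weak convergence noted in Step 3 and the compactness of $K$, the slope of each move at the moment it is performed differs from its slope at $\sigma$ by $o(1)$, uniformly in $k$.
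So the energy at $k$ drops by at least $2C_1\epsilon t\sum\psi_\alpha(k)-o(t)$.
Outside any neighborhood of $K_0$, the energy is bounded away from its maximum.
Therefore
\[\mathcal E(\sigma^t)\le\mathcal E(\sigma)-2C_1\epsilon t+o(t),\qquad\mathbf d(\sigma,\sigma^t)\le C_1t+o(t).\]
This contradicts \eqref{eq:ek}, and the claim follows.

\step{Step 5}
Take such a $k$ and pull back by $\phi_k$.
We obtain $u$ and $g\ge g_u$ on the round sphere.
With $\rho=\tr g$, we have $W\le\int\rho\,dA\le W+\epsilon^2$.
Sizes and slopes are homogeneous in $\beta$ and in $(\eta_j)$, and every concave pair is a limit of strict ones.
Hence
\[\int|g^\circ|\,dA\le2C_1\epsilon,\qquad I(\mathcal T;u,\rho)\ge-C_1\epsilon\|\mathcal T\|\]
for every test system $\mathcal T$.
Proposition \ref{prop:slack} gives $\int(\rho-e(u))\,dA=O(\epsilon)$.
Since $g-g_u\ge0$, it follows that $\int|g-g_u|\,dA=O(\epsilon)$.
We may therefore replace $g$ by $g_u$ in the estimates above, with errors $O(\epsilon)$.
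Letting $\epsilon\to0$ gives the desired sequence.
\end{proof}

\section{A density estimate}\label{sec:dens}

In this section we show that an almost harmonic sequence with little energy cannot carry any of it far from its boundary values.

\begin{prop}\label{prop:dens}
There is $\epsilon_0=\epsilon_0(n,D,v)>0$ with the following property.
Let $(u_i)$ be almost harmonic, let $\Omega_i\subset S^2$ be discs or annuli bounded by circles, and let $P\subset M$ be closed.
Suppose that the trace of $u_i$ on $\partial\Omega_i$ takes values within distance $o(1)$ of $P$, and that the measures
\[\nu_i:=(u_i)_*\bigl(1_{\Omega_i}e(u_i)\,dA\bigr)\]
converge weakly to $\nu$ with $\nu(M)\le\epsilon$, where $0<\epsilon\le\epsilon_0$.
Then $\nu$ is supported in the $C\sqrt\epsilon$-neighborhood of $P$.
\end{prop}

The analytic ingredient is the following lemma, for which we do not know a reference.

\begin{lem}\label{lem:jac}
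Let $w_1,w_2\in W^{1,2}(S^2)$ with $\|dw_j\|_2\le\Lambda$.
Let $h\ge0$ be a function with integral $m$.
Suppose that for $j=1,2$ and all smooth $\eta\ge0$,
\[\int\bigl(\langle d\eta,dw_j\rangle+\eta h\bigr)\,dA\ge-\delta(\|\eta\|_\infty+\|d\eta\|_2).\]
Then, with an absolute constant $C_0$,
\[\int|dw_1\wedge dw_2|\le C_0(m+\delta)^2+2\delta(\Lambda+\delta).\]
\end{lem}

\begin{proof}
By the Hahn--Banach sandwich theorem, we can add to the left-hand side of the hypothesis a linear functional of norm $\le\delta$ so that the sum is nonnegative on all $\eta\ge0$.
The norm here is dual to $\|\eta\|_\infty+\|d\eta\|_2$.
Such a functional has the form
\[\eta\mapsto\int\eta\,d\tau_j+\int\langle d\eta,dz_j\rangle\,dA,\qquad|\tau_j|(S^2)\le\delta,\quad\|dz_j\|_2\le\delta.\]
Put $w_j'=w_j+z_j$.
Then $-\Delta w_j'+h+\tau_j$ is a nonnegative measure.
Testing with $\eta=1$ shows that its mass is at most $m+\delta$.
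So $\omega_j:=\Delta w_j'$ is a signed measure with total mass zero and total variation $\le2(m+\delta)$.

In a stereographic chart whose pole is not an atom of $\omega_1$ or $\omega_2$,
\[\nabla w_j'(x)=\frac1{2\pi}\int\frac{x-y}{|x-y|^2}\,d\omega_j(y).\]
Consider the integral
\[\int_{\mathbb R^2}\frac{|(x-y)\wedge(x-y')|}{|x-y|^2\,|x-y'|^2}\,dx.\]
It vanishes if $y=y'$.
If $y\neq y'$, it converges, because the integrand is $O(|x-y|^{-1})$ near $y$, similarly near $y'$, and $O(|x|^{-3})$ at infinity.
It is invariant under similarities, so its value does not depend on the distinct points $y,y'$.
Fubini's theorem now gives $\int|dw_1'\wedge dw_2'|\le C_0(m+\delta)^2$.
The lemma follows from
\[dw_1\wedge dw_2=dw_1'\wedge dw_2'-dz_1\wedge dw_2'-dw_1\wedge dz_2.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dens}]
We may assume that $s_0\le b/20$ and that \eqref{eq:chi} holds for $s\le s_0$.

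\step{Step 1}
We show that if $s\le s_0$ and $|pP|\ge5s$, then
\begin{equation}\label{eq:quad}
\nu(B(p,s))\le Cs^{-2}\nu(B(p,5s))^2.
\end{equation}
For $q\in Q$ with $|qp|\ge b/2$, set
\[f_q:=\chi_{p,s}\cdot(\dist_q-|qp|+3s).\]
The second factor lies in $[0,6s]$ on the support of the first.
So $\Lip f_q\le C$ and $f_q''\le C/s$.
Let $0\le\zeta\le1$ be a Lipschitz function that equals $1$ near $\bar B(p,3s)$ and vanishes outside $B(p,4s)$.
Then $(f_q,C\zeta/s)$ is a concave pair.

For large $i$, the functions $1_{\Omega_i}\zeta(u_i)$ and $w_{q,i}:=1_{\Omega_i}f_q(u_i)$ belong to $W^{1,2}(S^2)$, with norms bounded independently of $i$, because their traces on $\partial\Omega_i$ vanish.
Given a smooth $\eta\ge0$, insert $\eta1_{\Omega_i}\zeta(u_i)$ in \eqref{eq:ah}.
Since $\zeta=1$ near $\supp f_q$, we obtain the hypothesis of Lemma \ref{lem:jac} for the functions $w_{q,i}$, with
\[\delta\to0,\qquad m\le Cs^{-1}\nu_i(B(p,4s)).\]
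Hence, for any two such points $q,q'$,
\begin{equation}\label{eq:jac}
\limsup_{i\to\infty}\int|dw_{q,i}\wedge dw_{q',i}|\le Cs^{-2}\nu(B(p,5s))^2.
\end{equation}

On $\Omega_i\cap u_i^{-1}(B(p,s))$ we have $dw_{q,i}=d(\dist_q\circ u_i)$.
By \eqref{eq:first} and Lemma \ref{lem:net}, $g_{u_i}\le C\sum_qdw_{q,i}^2$ there.
The Cauchy--Binet formula then gives
\[e(u_i)\le2\sqrt{\det g_{u_i}}+2|g_{u_i}^\circ|\le C\sum_{q,q'}|dw_{q,i}\wedge dw_{q',i}|+2|g_{u_i}^\circ|.\]
Integrating and using \eqref{eq:jac}, we get \eqref{eq:quad}.

\step{Step 2}
Put $\vartheta(s)=\nu(B(p,s))/s^2$.
Then \eqref{eq:quad} reads $\vartheta(s)\le C_2\vartheta(5s)^2$ for some $C_2=C_2(n,D,v)$.
Let $s_*=\sqrt{2C_2\epsilon}$, and choose $\epsilon_0$ so that $s_*\le s_0$.
Since $C_2\vartheta(s_*)\le1/2$, induction gives
\[C_2\vartheta(5^{-j}s_*)\le2^{-2^j}\]
for every $p$ with $|pP|\ge s_*$.
The set of such points is covered by at most $C(5^{-j}s_*)^{-n}$ balls of radius $5^{-j}s_*$ centered in it.
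Letting $j\to\infty$ shows that it has $\nu$-measure zero.
\end{proof}

\section{Compactness and regularity}\label{sec:cpt}

In this section we prove the following theorem.
We decrease $\epsilon_0$ whenever a radius of the form $C\sqrt{\epsilon_0}$ has to be less than $s_0$.

\begin{thm}\label{thm:cpt}
\begin{enumerate}
\item Every almost harmonic sequence has a subsequence that converges in $L^2$ to a harmonic sphere $u$, with
\[e(u_i)\,dA\rightharpoonup e(u)\,dA+\sum_jm_j\delta_{x_j},\]
where the sum is finite and each $m_j\ge\epsilon_0$.
\item Every harmonic sphere is H\"older continuous with exponent $C^{-1}$.
If its energy is at most $\epsilon_0$, then it is constant.
\end{enumerate}
\end{thm}

\begin{proof}
Pass to a subsequence so that $u_i\to u$ in $L^2$ and the measures $(\mathrm{id},u_i)_*(e(u_i)\,dA)$ converge to a measure $\hat\mu$ on $S^2\times M$.
Let $\mu$ be its projection to $S^2$.
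Since $g_{u_i}^\circ\to0$ in $L^1$, lower semicontinuity gives
\begin{equation}\label{eq:lsc}
g_u\,dA\le\tfrac12g_0\,\mu.
\end{equation}
The limit of \eqref{eq:ah} is
\begin{equation}\label{eq:lim}
\int\langle d\eta,d(f\circ u)\rangle\,dA+\int\eta(x)\lambda(y)\,d\hat\mu(x,y)\ge0
\end{equation}
for all Lipschitz $\eta\ge0$.
Let $\Omega$ be the complement of the finite set of atoms of $\mu$ with mass $\ge\epsilon_0$.

\step{Step 1}
Suppose $r\le1/2$ and $\mu(\bar B(x,2r))\le\epsilon$, where $0<\epsilon\le\epsilon_0$.
We show that there is a ball $B^*=\bar B(p,C\sqrt\epsilon)$ such that
\begin{equation}\label{eq:osc}
\hat\mu\bigl(B(x,r)\times(M\setminus B^*)\bigr)=0,\qquad u\in B^*\text{ a.e.\ on }B(x,r).
\end{equation}

By the Courant--Lebesgue lemma, for large $i$ there is $r_i\in(r,2r)$ such that $u_i$ restricts on $\partial B(x,r_i)$ to a closed curve of length $\le C\sqrt\epsilon$.
Along a subsequence, these curves lie in a fixed closed ball $P$ of radius $C\sqrt\epsilon$ with center $p$.
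Proposition \ref{prop:dens} with $\Omega_i=B(x,r_i)$ gives the first assertion.

Choose $R=C\sqrt\epsilon$ so that $B(p,R)$ contains both $P$ and $\supp\nu$.
Then the Dirichlet integrals of the functions $1_{\Omega_i}(|pu_i|-R)_+$ tend to zero.
These functions vanish outside $B(x,2r)$, so they tend to zero in $L^2$.
This gives the second assertion.

\step{Step 2}
In the same situation, apply \eqref{eq:lim} to the pair of Proposition \ref{prop:conc} for the ball $B^*$.
For $\eta\ge0$ supported in $B(x,r)$, we get
\begin{equation}\label{eq:cacc}
\int\eta\,d\mu\le C\sqrt\epsilon\int|d\eta|\sqrt{e(u)}\,dA.
\end{equation}
This applies at every $x\in\Omega$ for small $r$.
Taking logarithmic cutoffs with $\eta(x)=1$ and $\|d\eta\|_2\to0$, we see that $\mu$ has no atoms in $\Omega$.

Hence we can let $\epsilon\to0$ with $r$ in \eqref{eq:osc}.
It follows that $u$ has a continuous representative on $\Omega$, and that over $\Omega$ the measure $\hat\mu$ is concentrated on its graph.
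Thus \eqref{eq:lim} becomes
\begin{equation}\label{eq:lim2}
\Delta(f\circ u)\le(\lambda\circ u)\,\mu\quad\text{on }\Omega.
\end{equation}
With a standard cutoff, \eqref{eq:cacc} also gives
\begin{equation}\label{eq:hole}
\mu(B(x,r/2))^2\le C\mu(\bar B(x,2r))\int_{B(x,r)\setminus B(x,r/2)}e(u)\,dA.
\end{equation}

\step{Step 3}
We show that $\mu=e(u)\,dA$ on $\Omega$.
At almost every point $x$ with respect to the singular part of $\mu$, we have
\[r^{-2}\mu(B(x,r))\to\infty,\qquad\int_{B(x,r)}e(u)\,dA=o(\mu(B(x,r))).\]
The first property implies that $\mu(\bar B(x,2r))\le100\mu(B(x,r/2))$ for some arbitrarily small $r$.
If $x\in\Omega$, the second then contradicts \eqref{eq:hole}.
So $\mu=\rho\,dA$ on $\Omega$, and $\rho\ge e(u)$ by \eqref{eq:lsc}.

By \eqref{eq:lim2}, Proposition \ref{prop:slack} applies with $\epsilon=0$ and gives $\rho=e(u)$.
The two sides of \eqref{eq:lsc} now have the same trace on $\Omega$, so they are equal there.
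Thus $u$ is conformal and satisfies \eqref{eq:harm} on $\Omega$.
Since $f\circ u\in W^{1,2}$ and $e(u)\in L^1$, logarithmic cutoffs extend \eqref{eq:harm} across the finite set $S^2\setminus\Omega$.
This proves (1).

\step{Step 4}
If $u$ is a harmonic sphere, then the constant sequence $u_i=u$ is almost harmonic, with $\mu=e(u)\,dA$ and $\Omega=S^2$.
So $u$ is continuous.
Let $E(r)$ be its energy on $B(x,r)$.
For small $r$, \eqref{eq:hole} gives
\[E(r/2)^2\le CE(2r)\bigl(E(2r)-E(r/2)\bigr),\]
and therefore $E(r/2)\le(1-c)E(2r)$.
Iterating this and using \eqref{eq:osc}, we obtain H\"older continuity with an exponent depending only on $n$, $D$, $v$.

Finally, suppose $E(u)\le\epsilon_0$.
Covering $S^2$ by boundedly many balls of radius $1/2$ and using \eqref{eq:osc}, we see that $u(S^2)$ lies in a ball of radius $C\sqrt{\epsilon_0}\le s_0$.
Integrate \eqref{eq:harm} over $S^2$ for the corresponding pair of Proposition \ref{prop:conc}.
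The result is $E(u)\le0$.
\end{proof}

\begin{rem}\label{rem:smooth}
Suppose an open set $V\subset M$ is a smooth Riemannian manifold, and let $u$ be a harmonic sphere.
Applying \eqref{eq:harm} to $\pm f$ for $f\in C_c^\infty(V)$ gives
\[|\Delta(f\circ u)|\le|\operatorname{Hess}f|(u)\,e(u).\]
So the tension field of $u$ is locally integrable on $u^{-1}(V)$.
Taking for $f$ normal coordinates centered at the points of a countable dense set shows that it vanishes.
This is Ishihara's characterization of harmonic maps \cite{I}.
Being continuous, $u$ is smooth on $u^{-1}(V)$, and it is a branched minimal immersion on each component where it is nonconstant.
\end{rem}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:width}}\label{sec:proof}

We first show that no energy is lost in necks.

\begin{lem}\label{lem:neck}
Let $(u_i)$ be almost harmonic.
Let $Z_i\subset S^2$ be annuli bounded by circles, conformally identified with $[0,l_i]\times S^1$, where $l_i\to\infty$.
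Suppose the energy of $u_i$ on $Z_i$ is at most $\epsilon_0$, and its energy on $[t,t+1]\times S^1$ tends to zero uniformly in $t$.
Then its energy on $Z_i$ tends to zero.
\end{lem}

\begin{proof}
We may pass to subsequences freely.
Choose circles in the first and last unit cylinders on which $u_i$ has length $o(1)$, and let $\Omega_i$ be the annulus between them.
The images of these circles converge to points $p_1$ and $p_2$.
By Proposition \ref{prop:dens}, the limit measure $\nu$ is supported in $\bar B(p_1,R)\cup\bar B(p_2,R)$, where $R=C\sqrt{\epsilon_0}$.

Let $\eta_i$ equal $1$ on $[1,l_i-1]\times S^1$, decrease linearly to $0$ on the two end cylinders, and vanish off $Z_i$.
Inserting $\eta_i$ in \eqref{eq:ah} gives $\int\lambda\,d\nu\ge0$ for every concave pair $(f,\lambda)$.
If $|p_1p_2|\le10R$, use the pair of Proposition \ref{prop:conc} for $\bar B(p_1,11R)$.
Otherwise use the pairs for $\bar B(p_1,R)$ and $\bar B(p_2,R)$ separately.
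In either case $\nu=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:width}]
By Theorems \ref{thm:minmax} and \ref{thm:cpt}, it remains to prove the following.
If $m$ is the mass of an atom of the limit energy measure $\mu$ of an almost harmonic sequence $(u_i)$, then $m$ is a finite sum of energies of harmonic spheres.
We follow the usual bubble tree construction (cf.\ \cite{Pa}) and argue by induction on $\lfloor2m/\epsilon_0\rfloor$.
Recall that $m\ge\epsilon_0$.

Work in a stereographic chart with the atom at $0$, and write $D(z,r)$ for Euclidean discs.
Fix $R_0$ with $\mu(\bar D(0,R_0)\setminus\{0\})<\epsilon_0/4$.
Among the discs in $D(0,R_0)$ on which $u_i$ has energy $m-\epsilon_0/2$, let $D(z_i,r_i)$ have the least radius.
Then $z_i\to0$ and $r_i\to0$.
For large $i$, the energy of $u_i$ on $D(0,R_0)\setminus D(z_i,r_i)$ is less than $\epsilon_0$, and its upper limit is at most $3\epsilon_0/4$.

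The maps $z\mapsto u_i(z_i+r_iz)$ form an almost harmonic sequence.
Let $\mu'$ be its limit energy measure along a subsequence.
By the minimality of $r_i$, the atoms of $\mu'$ in $\mathbb C$ have mass at most $m-\epsilon_0/2$.
By Theorem \ref{thm:cpt} and the induction hypothesis, $\mu'(\mathbb C)$ is a finite sum of energies of harmonic spheres.
So it suffices to show that $\mu'(\mathbb C)=m$.

Choose $R_i\to\infty$ and $\rho_i\to0$ so slowly that $R_ir_i/\rho_i\to0$ and the energy of $u_i$ on
\[Z_i=D(z_i,\rho_i)\setminus D(z_i,R_ir_i)\]
tends to $m-\mu'(\mathbb C)$.
For any $t_i\in[R_ir_i,\rho_i]$, a limit energy measure of the maps $z\mapsto u_i(z_i+t_iz)$ has mass at most $3\epsilon_0/4$ on $\mathbb C\setminus\{0\}$.
By Theorem \ref{thm:cpt}, it has no atoms there and the limit sphere is constant.
So this measure vanishes on $\mathbb C\setminus\{0\}$.
Thus the annuli $Z_i$ satisfy the hypothesis of Lemma \ref{lem:neck}, and $\mu'(\mathbb C)=m$.
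\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first construct a nontrivial family.
Since $M$ is an ANR and its universal cover $\tilde M$ is not contractible, there is a least $j\ge2$ with $\pi_j(M)\neq0$.
Let $K=S^{j-2}$, or a point if $j=2$.
Let $F$ be the composition of a degree one map $K\times S^2\to S^j$ with an essential map $S^j\to M$.
Then $F$ lifts to $\tilde M$, and by the Hurewicz theorem the lift is nonzero on $H_j$.
If $F$ were trivial, then lifting the homotopy would make this lift homotopic to a map that factors through $K$.
This is impossible, because $\dim K<j$.

By Theorem \ref{thm:width}, $W(F)>0$, and so there is a nonconstant harmonic sphere $u$ with $E(u)\le W(F)$.
Theorem \ref{thm:cpt}(2) gives the H\"older exponent and the bound $E(u)>\epsilon_0$.

For the upper bound, we use the Gromov--Hausdorff precompactness of $\mathcal A(n,D,v)$ together with Theorem \ref{thm:FMY}(3).
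They provide finitely many spaces $M_\alpha\in\mathcal A(n,D,v)$ such that every $M$ in the class receives a $C$-Lipschitz homotopy equivalence from one of them.
For each $M_\alpha$ that is not aspherical, fix a nontrivial Lipschitz family $F_\alpha$.
Its composition with the homotopy equivalence is a nontrivial $C$-Lipschitz family in $M$.
Taking this family for $F$, we get $E(u)\le W(F)\le C$ from \eqref{eq:upper}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The universal cover is again a closed Alexandrov space.
It has nonzero top-dimensional cohomology with $\mathbb Z_2$ coefficients \cite{GP}, so it is not contractible.
\end{proof}

\end{document}
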